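\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[a4paper,margin=2.3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cB}{\mathcal B}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Aut}{Aut}
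\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\disc}{disc}

\title{Conductors and uniform boundedness for Brauer groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In any smooth projective family over a number field, the Galois-invariant $\ell$-primary Brauer group and the N\'eron--Severi lattice of a fibre are bounded in terms of the ratio of its height to its conductor. The base may have any dimension, and for points of large height the bound does not depend on the degree. The same estimate shows that a weak form of Vojta's $abc$ conjecture implies uniform boundedness for all fibres of bounded degree that satisfy the Tate conjecture for divisors.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Let $k$ be a number field, let $\ell$ be a prime, and let $X\to S$ be a smooth projective morphism over a $k$-variety $S$, with geometrically connected fibres of dimension at least $2$. For a finite extension $K/k$ with absolute Galois group $G_K$ and a point $s\in S(K)$, consider the group
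$$\Br(X_{\bar s})^{G_K}[\ell^\infty].$$
It is finite if $X_s$ satisfies the $\ell$-adic Tate conjecture for divisors. When $S$ is a curve, Cadoret and Charles \cite{CC} bound its order, for such fibres, in terms of $[K:k]$. They rely on the open image theorems of Cadoret and Tamagawa \cite{CT1,CT2}, and through these on Faltings' theorems.

They ask whether the bound persists when $\dim S\geq 2$ \cite[Question 2.2.1]{CC}; for $K3$ surfaces this is the $\ell$-primary form of a conjecture of V\'arilly-Alvarado \cite{VA}. They also conjecture that the rational points at which the Galois image has large or infinite index are not Zariski dense \cite[Conjecture 2.2.2]{CC}. Both problems concern rational points on high covers of $S$, for which no substitute for Faltings' theorems is available.

\subsection{}\label{ss:results}
We solve both problems, over every base, for the points whose conductor is at least a fixed power, however small, of their exponential height.

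Fix an embedding of $S$ in a projective space, and let $h$ be $1$ plus the absolute logarithmic Weil height. For a continuous representation $W$ of $G_K$, set
$$r(W)=\frac1{[K:\Q]}\sum_{v\text{ ramified in }W}\log Nv,$$
where $v$ denotes a finite place of $K$ and $Nv$ its norm. Let $c(W)=r(\mathfrak w)$, where $\mathfrak w$ is the Lie algebra of the image of $G_K$ in $\GL(W)$, with the adjoint action. Unlike $r(W)$, this does not change when $W$ is twisted by a character of finite order. Finally, let $c(s)$ be the minimum of $c(W)$ over the irreducible constituents $W$ of the $G_K$-module $T_\ell(\Br(X_{\bar s}))\otimes\Q_\ell$, with $c(s)=+\infty$ if this module is zero. The quotient $h(s)/c(s)$ plays the role of the Szpiro ratio of an elliptic curve.

\begin{theorem}\label{thm:brauer}
For every $\eps>0$ there is a constant $C$ with the following property. For every finite extension $K/k$, of any degree, and every $s\in S(K)$ such that $c(s)\geq\eps h(s)+C$,
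$$\big|\Br(X_{\bar s})^{G_K}[\ell^\infty]\big|\leq C\qquad\text{and}\qquad|\disc\NS(X_{\bar s})|\leq C.$$
For every $d$, the same two quantities are bounded on the set of all $s\in S(K)$ with $[K:k]\leq d$ and $c(s)\geq\eps h(s)$.
\end{theorem}

The corresponding statement on Galois images needs no geometric origin. Let $S$ be smooth, and let $\rho:\pi_1(S)\to\Pi$ be a continuous surjection onto a compact $\ell$-adic Lie group. Let $\overline\Pi$ be the image of the kernel of $\pi_1(S)\to G_k$, and put $\fg=\Lie\overline\Pi$. We call $\rho$ \emph{admissible} if $\fg$ is semisimple and $\rho$ factors through the fundamental group of a smooth model of $S$ over some $\cO_k[1/N]$. The cohomology of a smooth projective family is admissible in every degree. For $s\in S(K)$, let $\Pi_s\subset\Pi$ be the image of $G_K$, which is defined up to conjugacy. Let $c_\rho(s)$ be the minimum of $r(\fa)$ over the nonzero $\Pi_s$-stable ideals $\fa$ of $\fg$. When $\fg$ is simple, $c_\rho(s)$ just counts the places where inertia acts nontrivially on $\fg$.

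\begin{theorem}\label{thm:galois}
Let $\rho$ be admissible with $\fg\neq0$, and let $\eps>0$.
\begin{enumerate}
\item There are a constant $C$ and a closed subset $Z\subsetneq S$ such that, for every finite extension $K/k$ and every $s\in(S\smallsetminus Z)(K)$ with $c_\rho(s)\geq\eps h(s)+C$, the image of $\Pi_s$ in $\Aut(\fg)$ has index at most $C$ in the image of $\Pi$. One can take for $Z$ a finite union of subvarieties of positive dimension, on the smooth locus of each of which the geometric monodromy has Lie algebra smaller than $\fg$.
\item For every $d$ there are a constant $C_d$ and a closed subset $Z_d\subsetneq S$ such that $[\Pi:\Pi_s]\leq C_d$ for every $s\in(S\smallsetminus Z_d)(K)$ with $[K:k]\leq d$ and $c_\rho(s)\geq\eps h(s)$.
\end{enumerate}
\end{theorem}

For hypersurfaces the hypothesis can be checked by factoring the discriminant. This gives an arithmetic Noether--Lefschetz theorem, Corollary \ref{cor:hyp}.

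These two theorems are unconditional. They leave out the points of very small conductor, and we cannot treat those points without a further assumption. However, the $abc$ conjecture with an arbitrarily large exponent, in the higher-dimensional form stated as Conjecture \ref{conj:abc}, is enough.

\begin{theorem}\label{thm:cond}
Assume Conjecture \ref{conj:abc}. Let $k$ be any finitely generated field of characteristic zero, let $X\to S$ be as above, and let $d\geq1$. There is a constant $C_d$ such that the following hold for the points $s\in S(K)$ with $[K:k]\leq d$.
\begin{enumerate}
\item Suppose that $S$ is smooth, and let $\Pi$ be the image of $\pi_1(S)$ acting on $H^2(X_{\bar\eta},\Q_\ell(1))$, or on any other fixed $H^j(X_{\bar\eta},\Q_\ell(m))$. The points with $[\Pi:\Pi_s]>C_d$ are not Zariski dense.
\item One has $|\disc\NS(X_{\bar s})|\leq C_d$. If $X_s$ satisfies the $\ell$-adic Tate conjecture for divisors, then $|\Br(X_{\bar s})^{G_K}[\ell^\infty]|\leq C_d$.
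\end{enumerate}
\end{theorem}

\subsection{}
Bounds in terms of a Szpiro ratio go back to Frey and to Hindry and Silverman \cite{HS}, for the torsion of elliptic curves. Looper and Yap \cite{LY} recently proved uniform boundedness of torsion for traceless abelian varieties over function fields of characteristic zero. Gao and Gu \cite{GG} bound the torsion of simple, semistable, principally polarized abelian varieties over number fields in terms of the dimension, the degree and two ratios of Szpiro type. These arguments take place on the abelian variety and use its group law, which has no counterpart for Brauer classes. The closest precedent for Theorem \ref{thm:cond} is due to Abramovich and V\'arilly-Alvarado \cite{AV}. They show that a full level structure on an abelian variety forces a truncated counting function to be small, and deduce from Vojta's conjecture that the level is bounded. For unconditional uniformity results in special cases, see \cite{OS} for complex multiplication, \cite{BBV} for one-dimensional moduli of $K3$ surfaces, and \cite{DR} for abelian threefolds of Picard type.

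A full level cover is highly ramified along the whole boundary. The covers that parametrize Brauer classes are not, and this is the difficulty to overcome. We use the fact that their slightly ramified boundary components have small degree relative to the cover. For curves, this is the fact behind the genus estimates of \cite{CT1}, from which we also borrow the towers of covers. We then construct an auxiliary section vanishing to high order along these components, in the spirit of Runge's method \cite[\S9.6]{BG}, and evaluate it at all places at once. The proof uses compactness, and our constants are not explicit.

\bigskip
\noindent\textbf{Outline of the paper.}
Section \ref{sec:estimate} contains the main estimate, Proposition \ref{prop:key}. Theorems \ref{thm:brauer} and \ref{thm:galois} are deduced from it in Section \ref{sec:proofs}, and Theorem \ref{thm:cond} in Section \ref{sec:cond}.

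\bigskip
\noindent\textbf{Notation.}
A variety is an integral quasi-projective scheme over a field, and $\eta$ is the generic point of $S$. N\'eron--Severi groups are taken modulo torsion, with the pairing $a\cdot b\cdot L^{\dim X_s-2}$ given by a fixed relatively ample class $L$. For the standard properties of heights we refer to \cite{BG}. In particular, a morphism of varieties $f:S'\to S$ satisfies $h(f(s'))=O(h(s'))$ on all algebraic points, and the reverse estimate holds if $f$ is finite. Implied constants never depend on the field of definition of a point.

\section{An estimate for the conductor of exceptional points}\label{sec:estimate}

In this section $S$ is a smooth variety over the number field $k$, and $\rho:\pi_1(S)\to\Pi$ is admissible.

Let us justify that cohomological representations are admissible. They extend to a model by smooth and proper base change. The neutral component $G$ of the Zariski closure of $\overline\Pi$ is semisimple \cite[4.2.9]{De}. By \cite[Corollary 7.9]{Bo}, $\fg$ and $\Lie G$ have the same derived algebra, so $\fg=\Lie G$.

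\subsection{}\label{ss:limits}
A sequence of points $s_i\in S(K_i)$, with each $K_i/k$ finite, is \emph{generic} if every proper closed subset of $S$ contains only finitely many of its terms. Every sequence has a subsequence that is generic in some closed subvariety. As $S$ has countably many closed subsets, given dense sets of points $\Sigma_1,\Sigma_2,\dots$ one can choose a generic sequence with $s_i\in\Sigma_i$.

An open subgroup $U\subset\Pi$ defines a connected finite \'etale cover $S_U\to S$. A point $s\in S(K)$ with $\Pi_s\subset U$ lifts to a point of $S_U(K)$ with the same Galois image.

Fix a decreasing basis $\Pi(n)$ of open normal subgroups of $\Pi$. Closed subgroups $\Pi_i$ \emph{converge} to a closed subgroup $H$ if, for each $n$, we have $\Pi_i\Pi(n)=H\Pi(n)$ for all large $i$. A diagonal argument shows that every sequence of closed subgroups has a convergent subsequence. Given points $s_i$, we always write $\Pi_i$ for a chosen representative of the conjugacy class of $\Pi_{s_i}$, and $\fh$ for $\Lie H$.

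\begin{lemma}\label{lem:limit}
Assume that $\Pi_i$ converges to $H$.
\begin{enumerate}
\item If $H$ is open, then $\Pi_i=H$ for all large $i$.
\item If the degrees $[K_i:k]$ are bounded and $\fg\subset\fh$, then $H$ is open.
\end{enumerate}
\end{lemma}

\begin{proof}
The Frattini subgroup of a compact $\ell$-adic Lie group is open \cite[\S10.6]{Se}. So if $H$ is open, its Frattini subgroup contains some $\Pi(n)$, and $\Pi_i\Pi(n)=H$ forces $\Pi_i=H$. If $[K_i:k]\leq d$, then $\Pi_i\overline\Pi$ has index at most $d$ in $\Pi$. The same is then true of $H\overline\Pi$, so $\Lie\Pi=\fh+\fg$. This gives (2).
\end{proof}

Given $H$, write
$$\fg=\fa\oplus\fb,$$
where $\fb$ is the sum of the simple ideals of $\fg$ contained in $\fh$, and $\fa$ is the sum of the others. Both summands are stable under $H$. Their stabilizer in $\Pi$ is open, so it contains $\Pi_i$ for all large $i$. We then write $r(\fa,s_i)$ for the value of $r$ on the $G_{K_i}$-module $\fa$.

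\begin{proposition}\label{prop:key}
Let $s_i\in S(K_i)$ be a generic sequence such that $\Pi_i$ converges to $H$. Then, for every $\eps>0$,
$$r(\fa,s_i)\leq\eps h(s_i)+O(1)\qquad\text{as }i\to\infty.$$
\end{proposition}

The degrees $[K_i:k]$ are arbitrary here. The proof, given in \S\ref{ss:proofkey}, requires three lemmas.

\subsection{}
The first lemma counts fixed points.

\begin{lemma}\label{lem:fixed}
Assume that $\fa$ is stable under $\Pi$, and let $\gamma\in\Pi$ act nontrivially on $\fa$. The proportion of elements of $\Pi/H\Pi(n)$ fixed by $\gamma$ tends to $0$ as $n\to\infty$.
\end{lemma}

\begin{proof}
This proportion is the Haar measure of $\{g:g^{-1}\gamma g\in H\Pi(n)\}$. It decreases to the measure of $F=\{g:g^{-1}\gamma g\in H\}$. Since $H$ is a closed analytic submanifold of $\Pi$, the set $F$ is locally defined by the vanishing of convergent power series. The zero set of a nonzero power series has measure zero. So if $F$ has positive measure, it contains a coset $gU$ of an open subgroup $U$.

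Put $\delta=g^{-1}\gamma g$, and let $H'\subset H$ be the closed subgroup generated by the elements $u^{-1}\delta u$ for $u\in U$. It is normalized by $U$, so $\Lie H'$ is an ideal of $\Lie\Pi$. The map $u\mapsto\delta^{-1}u^{-1}\delta u$ sends $U$ into $H'$, and its differential at $1$ is $1-\Ad(\delta^{-1})$. This differential preserves $\fa$ and is nonzero on it. Hence $\fa\cap\Lie H'$ is a nonzero ideal of $\fg$ contained in $\fh$, contrary to the definition of $\fa$.
\end{proof}

\subsection{}\label{ss:local}
A \emph{good model} is a pair $(\overline\cS,\cD)$ over a ring $R=\cO_k[1/N]$ with the following properties.
\begin{itemize}
\item The scheme $\overline\cS$ is integral, smooth and projective over $R$, and $\cD$ is a relative simple normal crossings divisor.
\item The generic fibre of $\overline\cS\smallsetminus\cD$ is $S$, and $\rho$ factors through $\pi_1(\overline\cS\smallsetminus\cD)$.
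\item The order of every finite continuous quotient of $\Pi$ is invertible in $R$.
\end{itemize}
Good models exist by resolution of singularities, because $\Pi$ has an open pro-$\ell$ subgroup. A point $s\in S(K)$ has a reduction in $\overline\cS$ at each place $v\nmid N$. Intersection multiplicities at $v$ are computed with the normalization $v(K^\times)=\Z$.

Let $z\in\overline\cS$, let $O$ be a strict henselization at $z$, and let $t_1,\dots,t_a\in O$ be equations of the components of $\cD$ through $z$. By Abhyankar's lemma \cite[XIII, 5.3]{SGA1}, the restriction of $\rho$ to $\Spec O[1/t_1\cdots t_a]$ factors through the group $\varprojlim\mu_n^a$ of the Kummer covers
$$O_n=O[t_1^{1/n},\dots,t_a^{1/n}],\qquad n\text{ invertible in }R.$$
A topological generator of $\varprojlim\mu_n$ therefore gives commuting elements $\gamma_1,\dots,\gamma_a\in\Pi$. Each $\gamma_j$ generates, topologically, an inertia group at the generic point of the component $t_j=0$. Part (1) of the next lemma is well known; compare \cite{Be}.

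\begin{lemma}\label{lem:local}
\begin{enumerate}
\item If $s\in S(K)$ reduces to $z$ at $v$, and $m_j=v(t_j(s))$, then the image in $\Pi$ of inertia at $v$ is topologically generated by a conjugate of $\prod_j\gamma_j^{m_j}$.
\item Let $U\subset\Pi$ be open, and let $\pi:\cY\to\overline\cS$ be the normalization of $\overline\cS$ in $S_U$. Then $\pi$ is finite and flat. For each component $\cE$ of $\cD$, the irreducible components of $\pi^{-1}(\cE)$ are pairwise disjoint.
\item Let $\gamma_\cE$ generate an inertia group along $\cE$, and let $m\geq1$. Let $\cB$ be the open and closed subscheme of $\pi^{-1}(\cE)$ formed by the components whose ramification index divides $m$. The degree of $\cB\to\cE$ is the number of fixed points of $\gamma_\cE^m$ on $\Pi/U$. If $s\in S(K)$ meets $\cE$ at $v$ with multiplicity $m$, and meets no other component of $\cD$ at $v$, then every lift of $s$ to $S_U(K)$ meets $\cB$ at $v$.
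\end{enumerate}
\end{lemma}

\begin{proof}
Inertia at $v$ acts on $t_j(s)^{1/n}$ through the $m_j$-th power of the tame character, and the tame character maps onto $\mu_n$. This gives (1).

Over $\Spec O$, the scheme $\cY$ is a disjoint union of pieces $\Spec O_n^{\,\Gamma}$, for subgroups $\Gamma\subset\mu_n^a$. The ring $O_n^{\,\Gamma}$ is free over $O$, with a basis of invariant monomials. In each piece, the locus $t_1=0$ is the image of the irreducible subscheme $t_1^{1/n}=0$ of $\Spec O_n$. So every point of $\pi^{-1}(\cE)$ lies on only one irreducible component. This gives (2).

Suppose that $\cE$ is the only component through $z$. The pieces are then the schemes $\Spec O[t_1^{1/e}]$, one for each cycle of $\gamma_\cE$ on $\Pi/U$, where $e$ is the length of the cycle and also the ramification index. The sum of the lengths that divide $m$ is the number of fixed points of $\gamma_\cE^m$. A $K$-rational lift of $s$ passing through such a piece provides an $e$-th root of $t_1(s)$ in an unramified extension of $K_v$. Hence $e$ divides $m$.
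\end{proof}

\subsection{}
The last lemma produces the auxiliary section. The point is that $\delta$ does not depend on the cover.

\begin{lemma}\label{lem:section}
Let $P$ be a smooth projective variety over $k$ of dimension $n\geq1$, and let $E\subset P$ be a prime divisor. Let $A$ be a divisor such that $A$ and $A+E$ are very ample, and let $t\geq1$ be an integer. There is $\delta>0$ with the following property. Let $\pi:Y\to P$ be finite and flat with $Y$ integral, and let $B$ be an open and closed subscheme of $\pi^{-1}(E)$, of degree $b\leq\delta\deg\pi$ over $E$. Then some positive multiple of the Cartier divisor $\pi^*A-tB$ has a nonzero section.
\end{lemma}

\begin{proof}
Near $B$, the divisors $B$ and $\pi^*E$ coincide. So $B$ is Cartier, and
$$\cO_Y(q\pi^*A-jB)\big/\cO_Y(q\pi^*A-(j+1)B)\simeq(\pi|_B)^*\cO_E(qA-jE).$$
For $0\leq j<tq$, multiplication by nonzero sections of $\cO_E(A+E)$ and $\cO_E(A)$ embeds $\cO_E(qA-jE)$ in $\cO_E((1+t)qA)$. This remains an embedding after the flat pullback to $B$. Therefore
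\begin{align*}
h^0\big(Y,q(\pi^*A-tB)\big)&\geq h^0(Y,q\pi^*A)-tq\,h^0\big(B,(1+t)q\pi^*A\big)\\
&=\frac{q^n}{n!}\Big(\deg\pi\cdot A^n-b\,nt(1+t)^{n-1}A^{n-1}\!\cdot E\Big)+o(q^n).
\end{align*}
Any positive $\delta<A^n/\big(nt(1+t)^{n-1}A^{n-1}\!\cdot E\big)$ will do.
\end{proof}

\subsection{}\label{ss:proofkey}
We can now prove the estimate.

\begin{proof}[Proof of Proposition \ref{prop:key}]
Replace $\Pi$ by the stabilizer of $\fa$, the variety $S$ by the corresponding cover, and the $s_i$, for large $i$, by their lifts. So $\fa$ is now stable under $\Pi$. For a set $\Sigma$ of finite places of $K_i$, put
$$w(\Sigma)=\frac1{[K_i:\Q]}\sum_{v\in\Sigma}\log Nv.$$

\smallskip
\emph{Step 1: large multiplicities.}
Choose a good model $(\overline\cS,\cD)$. The places dividing $N$ have total weight at most $\log N$. For $v\nmid N$, let $m_v$ be the intersection multiplicity of $s_i$ with $\cD$ at $v$. If $m_v=0$, then $\fa$ is unramified at $v$. There is a constant $C_0$ such that
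$$\frac1{[K_i:\Q]}\sum_{v\nmid N}m_v\log Nv\leq C_0h(s_i).$$
Fix an integer $M\geq2C_0/\eps$. The places with $m_v>M$ have total weight at most $\frac\eps2h(s_i)$. It remains to treat those with $1\leq m_v\leq M$.

\smallskip
\emph{Step 2: separating the branches.}
Blowing up the intersection of two components of $\cD$ gives a new good model over $R$. Its boundary is the pullback of $\cD$ minus the exceptional divisor. So $m_v$ does not increase, and it drops if the reduction of $s_i$ lies on the centre. It also stays positive.

Call a \emph{round} the following operation: list the pairs of components of the current boundary, and blow up in turn the intersections of their strict transforms. If the reduction of $s_i$ at $v$ lies on two components at the start of a round, then $m_v$ drops during that round. If it lies on a single component, the round does not affect it. We perform $M$ rounds and keep the notation $(\overline\cS,\cD)$ for the result, which does not depend on $i$.

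Each remaining place now has a \emph{type} $(\cE,m)$: at $v$, the point $s_i$ meets a single component $\cE$ of $\cD$, with multiplicity $m\leq M$. There are finitely many types. By Lemma \ref{lem:local}(1), $\fa$ is ramified at a place of type $(\cE,m)$ only if $\gamma_\cE^m$ acts nontrivially on $\fa$. Fix such a type, and let $\Sigma_i$ be the set of places of $K_i$ of that type. It suffices to prove that $w(\Sigma_i)\leq\eps'h(s_i)+O(1)$ for every $\eps'>0$.

\smallskip
\emph{Step 3: a single type.}
Let $P$ and $E$ be the generic fibres of $\overline\cS$ and $\cE$. Choose $A$ as in Lemma \ref{lem:section}, and a constant $C_1$ with $h_A\leq C_1h$ on $S$. Fix an integer $t\geq C_1/\eps'$, and let $\delta$ be given by that lemma. By Lemma \ref{lem:fixed}, there is a subgroup $U=H\Pi(n)$ such that $\gamma_\cE^m$ fixes at most $\delta[\Pi:U]$ elements of $\Pi/U$.

Let $\pi:\cY\to\overline\cS$ and $\cB$ be as in Lemma \ref{lem:local}, with generic fibres $Y$ and $B$. By Lemma \ref{lem:section}, a positive multiple of $\pi^*A-tB$ is linearly equivalent to an effective Cartier divisor $F$. Hence
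$$t\,h_B(y)\leq h_A(\pi(y))+O(1)$$
for all algebraic points $y$ of $Y$ outside $F$.

For large $i$ we have $\Pi_i\subset U$, so $s_i$ lifts to a point $y_i\in S_U(K_i)$. Since the sequence is generic, $s_i\notin\pi(F)$ for large $i$. The point $y_i$ does not lie on $B$, and by Lemma \ref{lem:local}(3) it meets the effective Cartier divisor $\cB$ at every place of $\Sigma_i$. Therefore
$$w(\Sigma_i)\leq h_B(y_i)+O(1)\leq\frac1th_A(s_i)+O(1)\leq\eps'h(s_i)+O(1).$$
This concludes the proof.
\end{proof}

\section{Proof of Theorems \ref{thm:brauer} and \ref{thm:galois}}\label{sec:proofs}

\subsection{}
We begin with Galois images.

\begin{proof}[Proof of Theorem \ref{thm:galois}]
Suppose that the first assertion of (1) fails. There is then a generic sequence with $c_\rho(s_i)\geq\eps h(s_i)+i$, along which the index in question tends to infinity. We may assume that $\Pi_i$ converges to some $H$. If $\fa\neq0$, then $c_\rho(s_i)\leq r(\fa,s_i)$ for large $i$, which contradicts Proposition \ref{prop:key}. So $\fg\subset\fh$. As every derivation of $\fg$ is inner, the image of $H$ in $\Aut(\fg)$ is open. By Lemma \ref{lem:limit}(1), applied in the image of $\Pi$, the groups $\Pi_i$ and $H$ have the same image for large $i$. This is a contradiction.

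The description of $Z$ follows by noetherian induction. Let $Z'$ be an irreducible component of $Z$. If the geometric monodromy on its smooth locus has Lie algebra $\fg$, apply what has just been proved to that locus. This replaces $Z'$ by a proper closed subset, at the cost of increasing $C$. If $Z'$ is a closed point, then $c_\rho$ is bounded on the points above it, because $r$ does not increase under field extension. Increasing $C$ then removes $Z'$.

If (2) fails, take a generic sequence of bounded degree with $c_\rho(s_i)\geq\eps h(s_i)$, with $[\Pi:\Pi_i]\to\infty$, and with $\Pi_i$ converging to some $H$. As $\dim S>0$, Northcott's theorem gives $h(s_i)\to\infty$. Proposition \ref{prop:key}, applied with $\eps/2$, again forces $\fg\subset\fh$. By Lemma \ref{lem:limit}, $H$ is open and $\Pi_i=H$ for large $i$, a contradiction.
\end{proof}

\subsection{}
Here is a concrete case. For a form $f\in\Z[x_0,\dots,x_{n+1}]$ with coprime coefficients, let $\|f\|$ be the largest absolute value of a coefficient, $X_f$ the hypersurface $f=0$, and $\Delta(f)$ the discriminant. If $\Delta(f)\neq0$, let $\Delta_1(f)$ be the product of the primes that divide $\Delta(f)$ exactly once.

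\begin{corollary}\label{cor:hyp}
Let $n\geq1$ and $e\geq3$, with $(n,e)\neq(2,3)$, and let $\eps>0$. There are a constant $C$ and a nonzero polynomial $Q$ on the space of forms of degree $e$, divisible by $\Delta$, such that the following holds whenever
$$Q(f)\neq0\qquad\text{and}\qquad\Delta_1(f)\geq\|f\|^\eps.$$
The image of $G_\Q$ acting on $V=H^n_{\mathrm{prim}}(X_{f,\overline\Q},\Q_\ell(\lfloor n/2\rfloor))$ has index at most $C$ in the monodromy group of the universal family over $\Q$. In particular $X_f$ satisfies the $\ell$-adic Tate conjecture. If $n=2$, then $X_f$ has geometric Picard number $1$ and $|\Br(X_{f,\overline\Q})^{G_\Q}[\ell^\infty]|\leq C$.
\end{corollary}

\begin{proof}
Let $S$ be the complement of $\Delta=0$ in the projective space of forms. By \cite{Bea}, $\fg$ is $\mathfrak{sp}(V)$ or $\mathfrak{so}(V)$. It is simple and acts absolutely irreducibly on $V$. The local monodromy along $\Delta=0$ is a nontrivial transvection or a reflection. It is not a scalar, so it acts nontrivially on $\fg$.

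Stratify the singular locus of $\Delta=0$ by smooth varieties. For all large primes $p$, the strata extend to smooth schemes over $\Z_p$ whose special fibres cover the singular locus modulo $p$. If $f$ reduces into that locus, Hensel's lemma gives $f'\equiv f\pmod p$ over $\Z_p$ at which $\Delta$ and its differential vanish. Then $p^2$ divides $\Delta(f)$.

So at a large prime dividing $\Delta_1(f)$, the point $f$ meets the discriminant at a smooth point, with multiplicity $1$. By Lemma \ref{lem:local}(1), whose proof is local, $\fg$ is ramified at that prime. Hence $c_\rho(f)\geq\eps\log\|f\|-O(1)$. Theorem \ref{thm:galois}(2), applied with $\eps/2$, gives the bound on the index once finitely many further forms are excluded.

The Galois images then all contain a fixed open subgroup $U$ of the monodromy group. No open subgroup fixes a nonzero vector of $V$, so all Tate classes are multiples of powers of the hyperplane class. For $n=2$, the $\ell$-primary geometric Brauer group is $T'\otimes\Q_\ell/\Z_\ell$ for a fixed lattice $T'\subset V$, and its group of $U$-invariants is finite.
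\end{proof}

\subsection{}\label{ss:NS}
In this subsection $k$ may be any finitely generated field of characteristic zero, and $S$ is smooth. Let $T$ be $H^2(X_{\bar\eta},\Z_\ell(1))$ modulo torsion, let $V=T\otimes\Q_\ell$, and let $\Pi\subset\GL(T)$ be the image of $\pi_1(S)$. For a point $s$, specialization gives inclusions
$$N_\eta:=\NS(X_{\bar\eta})\otimes\Q_\ell\ \subset\ N_s:=\NS(X_{\bar s})\otimes\Q_\ell\ \subset\ V.$$
We recall some consequences of the Kummer sequence; see \cite[\S2.1 and \S3.2]{CC}. One has $T_\ell(\Br(X_{\bar s}))=T/(T\cap N_s)$, and there is an exact sequence
\begin{equation}\label{eq:kummer}
0\to T_\ell(\Br(X_{\bar s}))\otimes\Q_\ell/\Z_\ell\to\Br(X_{\bar s})[\ell^\infty]\to H^3(X_{\bar s},\Z_\ell(1))_{\mathrm{tors}}\to0.
\end{equation}
The last term is finite, of order independent of $s$. N\'eron--Severi groups are saturated in $\ell'$-adic cohomology for every prime $\ell'$. So $N_s=N_\eta$ implies that $\NS(X_{\bar s})\simeq\NS(X_{\bar\eta})$ as lattices.

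\begin{lemma}\label{lem:NS}
Every $\fg$-stable subspace of $N_s$ is contained in $N_\eta$.
\end{lemma}

\begin{proof}
Embed $\bar k$ in $\C$. Let $G$ be the connected algebraic monodromy group, over $\Q$, acting on $H^2(X_{\bar s}(\C),\Q(1))$. Then $\fg=\Lie G\otimes\Q_\ell$. Let $N'$ be the largest subspace of $\NS(X_{\bar s})\otimes\Q$ that is stable under $\Lie G$. It is defined by linear conditions, so $N'\otimes\Q_\ell$ is the largest $\fg$-stable subspace of $N_s$.

A subgroup of finite index of the topological monodromy group preserves $N'$, a lattice in $N'$, the pairing, and the class $L\in N'$. By the Hodge index theorem, the pairing is definite on the orthogonal complement of $L$ in $N'$. So every class of $N'$ has a finite monodromy orbit. By the theorem of the fixed part and the Lefschetz theorem on $(1,1)$-classes, an algebraic class with finite orbit comes from $\NS(X_{\bar\eta})\otimes\Q$; see the proof of \cite[Proposition 3.2.1]{CC}.
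\end{proof}

\subsection{}
We return to a number field $k$.

\begin{proof}[Proof of Theorem \ref{thm:brauer}]
Suppose that the first assertion fails. There are then points $s_i\in S(K_i)$ with
\begin{equation}\label{eq:large}
c(s_i)\geq\eps h(s_i)+i
\end{equation}
at which the larger of the two quantities in the theorem tends to infinity. Pass to a subsequence, and replace $S$ by a smooth locally closed subvariety, so that the sequence is generic. With the notation of \S\ref{ss:NS}, we may also assume that $\Pi_i$ converges to some $H$. Write $\fg=\fa\oplus\fb$ as in \S\ref{ss:limits}, and let $W\subset V$ be the subspace killed by $\fb$. It contains $N_\eta$. It is stable under $\Lie\Pi$, and under $\Pi_i$ for large $i$.

\smallskip
\emph{Step 1: $W=N_\eta$.}
Since $\fg$ is a semisimple ideal, $\Lie\Pi=\fa\oplus\fb\oplus\fc$, where $\fc$ is the centralizer of $\fg$. The group $\overline\Pi$ acts trivially on $\fc\simeq\Lie(\Pi/\overline\Pi)$. Moreover, $\Pi/\overline\Pi$ is a quotient of the absolute Galois group of the field of constants of $S$. This quotient is unramified at almost all places, as one sees by restricting $\rho$ to a single closed point. So there is an integer $N$, independent of $i$, such that inertia at every place $v\nmid N$ of $K_i$ maps into $\overline\Pi$.

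If $v\nmid N$ and $\fa$ is unramified at $v$, inertia at $v$ therefore acts trivially on $(\Lie\Pi)/\fb$. For a constituent $W'$ of the $G_{K_i}$-module $W$, the Lie algebra of the image of $G_{K_i}$ in $\GL(W')$ is a subquotient of $(\Lie\Pi)/\fb$. Thus, by Proposition \ref{prop:key},
$$c(W')\leq r(\fa,s_i)+\log N\leq\eps h(s_i)+O(1).$$
Comparing with \eqref{eq:large}, we see that $W$ and $V/N_{s_i}$ have no common constituent when $i$ is large. So $W\subset N_{s_i}$, and Lemma \ref{lem:NS} gives $W=N_\eta$.

\smallskip
\emph{Step 2: conclusion.}
As $\fb$ acts semisimply on $V$, Step 1 shows that $\fb$ kills no nonzero vector of $V/N_\eta$. Since $\fb\subset\fh$, neither does $\fh$. Put $T'=T/(T\cap N_\eta)$.

We claim that $N_{s_i}=N_\eta$ for large $i$. The group $G_{K_i}$ acts on the lattice $\NS(X_{\bar s_i})$ through a finite group. By Minkowski's bound, the exponent of this group divides an integer $e$ independent of $i$. If the claim fails, then for infinitely many $i$ there is a vector $x_i\in T'\smallsetminus\ell T'$ fixed by $g^e$ for all $g\in\Pi_i$. A limit point of the $x_i$ is nonzero, and is fixed by $g^e$ for all $g\in H$. It is then killed by $\fh$, which is impossible.

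So, for large $i$, the lattice $\NS(X_{\bar s_i})$ is independent of $i$, and $T_\ell(\Br(X_{\bar s_i}))=T'$. By \eqref{eq:kummer}, the groups $(T'\otimes\Q_\ell/\Z_\ell)^{\Pi_i}$ must have unbounded order, and hence unbounded exponent. Along a subsequence we find $x_i\in T'\smallsetminus\ell T'$ fixed by $\Pi_i$ modulo $\ell^{n_i}$, with $n_i\to\infty$. A limit point is nonzero and fixed by $H$, which is again impossible. This proves the first assertion.

\smallskip
For the second assertion, apply the first with $\eps/2$. The points that it does not cover have bounded height and degree, so they lie above finitely many closed points of $S$. Each closed point gives rise to finitely many Galois images, because a compact $\ell$-adic Lie group has finitely many open subgroups of index at most $d$. Finally, $c(s)>0$ implies that $T_\ell(\Br(X_{\bar s}))$ has no nonzero invariant vector. So each of the corresponding groups $\Br(X_{\bar s})^{G_K}[\ell^\infty]$ is finite.
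\end{proof}

\section{Proof of the conditional variant}\label{sec:cond}

\subsection{}
The hypothesis of Theorem \ref{thm:cond} is the following.

\begin{conjecture}[Weak $abc$ conjecture]\label{conj:abc}
Let $Y$ be a smooth, projective, geometrically connected variety over a number field $k$, and let $D$ be a simple normal crossings divisor such that $K_Y+D$ is big. Fix a model of $(Y,D)$ over some $\cO_k[1/N]$ and an integer $d$. There are a constant $C$ and a closed subset $Z\subsetneq Y$ containing $D$ such that
$$h(y)\leq C\Big(1+\log|\disc K|+\sum_{y\text{ meets }D\text{ at }v}\log Nv\Big)$$
for all $y\in(Y\smallsetminus Z)(K)$ with $[K:k]\leq d$.
\end{conjecture}

This follows from Vojta's general $abc$ conjecture \cite{Vo}, which predicts a sharp constant. For rational points of $(\mathbb P^1_\Q,\{0,1,\infty\})$, it is the $abc$ conjecture with some fixed exponent in place of $1+\eps$.

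We also need two geometric results. A representation of the fundamental group of a normal complex variety is \emph{big} if it has infinite image on the normalization of every closed subvariety of positive dimension through a very general point.

\begin{fact}[Koll\'ar {\cite[Theorem 4.1]{Ko}}]\label{fact:kollar}
Let $M$ be a normal complex variety and $\tau$ a representation of its topological fundamental group. There is a dominant rational map $\mathrm{sh}$ from $M$ to a variety, with irreducible general fibres, with the following property: a closed subvariety through a very general point of $M$ is contracted by $\mathrm{sh}$ if and only if $\tau$ has finite image on its normalization.
\end{fact}

\begin{fact}[Cadorel--Deng--Yamanoi {\cite[Theorem A]{CDY}}]\label{fact:cdy}
A normal complex quasi-projective variety whose fundamental group has a big, Zariski dense representation in a semisimple complex algebraic group of positive dimension is of logarithmic general type.
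\end{fact}

\subsection{}
The next lemma lets us replace $S$ by a variety on which the monodromy is big.

\begin{lemma}\label{lem:descent}
Let $S$ be a smooth, geometrically connected variety over a number field $k\subset\C$, and let $\fa\neq0$ be a semisimple Lie algebra over $\Q_\ell$. Let $\tau:\pi_1(S)\to\Aut(\fa)$ extend to a model of $S$ and have open geometric image. After shrinking $S$, there is a smooth surjection $f:S\to S'$ of $k$-varieties, with geometrically irreducible generic fibre, such that $\tau=f^*\tau'$, where $\tau'$ extends to a model of $S'$ and is big on $S'_\C$.
\end{lemma}

\begin{proof}
Apply Fact \ref{fact:kollar} to $S_\C$. Finiteness of the monodromy of a subvariety can be read on \'etale fundamental groups, so it is preserved by $\Aut(\C/k)$. Send a general point to the closure of its $\mathrm{sh}$-fibre, viewed in the Chow variety of a projective closure of $S$. This rational map is invariant under $\Aut(\C/k)$, so it is defined over $k$. Let $S'$ be its image, and shrink $S$ and $S'$ so that $S'$ is smooth and $f:S\to S'$ is smooth and surjective.

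The map $G_{k(S)}\to G_{k(S')}$ is onto. Its kernel has finite image under $\tau$, since a very general fibre has finite monodromy. This finite group is normalized by an open subgroup of $\Aut(\fa)$, hence centralized by a smaller open subgroup. It therefore acts trivially on $\Lie\Aut(\fa)=\fa$, and is trivial. So $\tau$ comes from a representation $\tau'$ of $G_{k(S')}$.

Extend $f$ to a smooth surjection of models. Normalization commutes with smooth base change, and \'etaleness descends along $f$. So $\tau'$ is unramified on the model of $S'$. Finally, let $Z\subset S'_\C$ be a subvariety with finite monodromy through a very general point. A component of $f^{-1}(Z)$ that dominates $Z$ then passes through a very general point of $S_\C$ and has finite monodromy. It is contracted by $f$, so $Z$ is a point.
\end{proof}

\subsection{}
The weak $abc$ conjecture enters only through the following lower bound for conductors.

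\begin{lemma}\label{lem:lower}
Assume Conjecture \ref{conj:abc}. Let $S$ and $\tau$ be as in Lemma \ref{lem:descent}, with $\tau$ big on $S_\C$. For every generic sequence $s_i\in S(k)$, one has $h(s_i)=O(1+r(\fa,s_i))$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be a torsion-free open normal subgroup of the image of $\tau$, contained in the neutral component of the algebraic group $\Aut(\fa)$. Let $S_0\to S$ be the corresponding cover, viewed as a variety over its field of constants. Lift $s_i$ to a closed point $y_i$ of $S_0$, with residue field $K_i$. The extension $K_i/k$ has bounded degree, and it is unramified wherever $\fa$ is unramified at $s_i$. Hence
\begin{equation}\label{eq:disc}
\log|\disc K_i|=O(1+r(\fa,s_i)).
\end{equation}

We now construct a compactification of $S_0$ on which local monodromies cannot cancel. Start from a good model $\cY_0$ for $\pi_1(S_0)\to\Gamma$. For $z\in\cY_0$, let $\cD_j$, $j\in J$, be the boundary components through $z$. With the notation of \S\ref{ss:local}, put
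$$L_z=\Big\{m\in\Z^J:\prod_j\gamma_j^{m_j}=1\Big\}.$$
This subgroup is saturated, because $\Gamma$ is torsion-free. It is unchanged if $z$ is replaced by the generic point of the component of $\bigcap_{j\in J}\cD_j$ that contains $z$. So only finitely many pairs $(J,L_z)$ occur. For each pair, choose finitely many integral linear forms $\lambda$ on $\Z^J$ with common kernel $L_z$.

Each form gives a divisor $\Lambda=\sum\lambda_j\cD_j$, with positive and negative parts $\Lambda^+$ and $\Lambda^-$. By resolution of singularities, and after enlarging $N$, there is a good model $\cY$ with a morphism $\mu:\cY\to\cY_0$ that is an isomorphism over $S_0$ and makes all the ideals $\cO(-\Lambda^+)+\cO(-\Lambda^-)$ invertible. Near any point of $\cY$, each $\mu^*\Lambda$ is then either effective or the negative of an effective divisor. Let $\cD$ be the union of the boundary components of $\cY$ with nontrivial inertia.

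We claim that if a point $y\in S_0(K)$ meets $\cD$ at $v\nmid N$, then $\tau$ is ramified at $v$. Let $z'\in\cY$ be the reduction of $y$, and let $z=\mu(z')$. Let $\cE_u$ be the boundary components through $z'$, and $m'_u>0$ the multiplicities with which $y$ meets them. Let $a_u\in\Z^J$ be the vector of multiplicities of the divisors $\mu^*\cD_j$ along $\cE_u$. Inertia along $\cE_u$ is generated by $\prod_j\gamma_j^{a_{u,j}}$. Suppose that $\tau$ is unramified at $v$. Lemma \ref{lem:local}(1) gives $\sum m'_ua_u\in L_z$, so
$$\sum_um'_u\,\lambda(a_u)=0$$
for each form $\lambda$ chosen for $L_z$. The integers $\lambda(a_u)$ are the multiplicities of $\mu^*\Lambda$ at $z'$, so they all have the same sign, and therefore all vanish. Thus every $a_u$ lies in $L_z$, and no $\cE_u$ belongs to $\cD$. This proves the claim.

Let $(Y,D)$ be the generic fibre of $(\cY,\cD)$. By purity, $\tau$ extends to $Y\smallsetminus D$. Bigness is preserved by finite \'etale covers and by partial compactifications to which the representation extends. Choosing an embedding $\Q_\ell\subset\C$, we obtain a big, Zariski dense representation in the neutral component of $\Aut(\fa\otimes\C)$. By Fact \ref{fact:cdy}, $K_Y+D$ is big. The sequence $y_i$ is generic, so Conjecture \ref{conj:abc}, the claim and \eqref{eq:disc} give $h(y_i)=O(1+r(\fa,s_i))$. Since $h(s_i)=O(h(y_i))$, the lemma follows.
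\end{proof}

\subsection{}
We now compare the upper and lower bounds.

\begin{proposition}\label{prop:cond}
Assume Conjecture \ref{conj:abc}. Let $S$ be a smooth variety over a number field $k$, let $\rho$ be admissible, and let $d\geq1$. There is a constant $C_d$ such that the points $s\in S(K)$ with $[K:k]\leq d$ and $[\Pi:\Pi_s]>C_d$ are not Zariski dense.
\end{proposition}

\begin{proof}
Otherwise there is a generic sequence of bounded degree with $[\Pi:\Pi_i]\to\infty$. We may assume that $K_i$ is the residue field of $s_i$, and that it has degree exactly $d$.

\smallskip
\emph{Step 1: reduction to $d=1$.}
The conjugates of $s_i$ define a $k$-point $b_i$ of the scheme of unordered sets of $d$ distinct points of $S$. After passing to a subsequence, the $b_i$ are generic in a smooth locally closed subvariety $B$ of that scheme. Let $B'\subset B\times S$ be the universal family, which is finite \'etale of degree $d$ over $B$. It is connected, since its fibre at $b_i$ is $\Spec K_i$. It dominates $S$, since the $s_i$ are dense. So the arithmetic and geometric fundamental groups of $B'$ have open images in $\Pi$ and $\overline\Pi$ respectively.

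Let $\Pi'$ be the quotient of $\pi_1(B)$ by the intersection of the conjugates of $\ker(\pi_1(B')\to\Pi)$. An open subgroup of $\Pi'$ embeds in $\Pi^d$. The geometric Lie algebra of $\Pi'$ is a subalgebra of $\fg^d$ that maps onto each factor, so it is semisimple. It follows that $\pi_1(B)\to\Pi'$ is admissible. The image of $\pi_1(B')$ in $\Pi'$ maps onto an open subgroup of $\Pi$, so a bound on $[\Pi':\Pi'_{b_i}]$ would give a bound on $[\Pi:\Pi_i]$. We may therefore replace $(S,\Pi,s_i)$ by $(B,\Pi',b_i)$, and assume that $s_i\in S(k)$.

\smallskip
\emph{Step 2: reduction to big monodromy.}
We may assume that $\Pi_i$ converges to some $H$. By Lemma \ref{lem:limit}, the ideal $\fa$ in the decomposition $\fg=\fa\oplus\fb$ is nonzero. Lifting the points to a finite cover, we may assume that $\Pi$ stabilizes $\fa$. The variety $S$ has rational points, so it is geometrically connected. Let $\tau$ be the action of $\pi_1(S)$ on $\fa$, and let $f:S\to S'$ and $\tau'$ be given by Lemma \ref{lem:descent}. Then $\dim S'>0$, and the points $s'_i=f(s_i)$, defined for large $i$, form a generic sequence.

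The homomorphism $\kappa:\pi_1(S)\to\Pi/\overline\Pi$ factors through $G_k$ and is unramified at almost all places. So $(\tau',\kappa)$ defines an admissible quotient $\Pi'$ of $\pi_1(S')$. The group $\Pi'$ is the image of $\Pi$ in $\Aut(\fa)\times\Pi/\overline\Pi$. The kernel of $\Pi\to\Pi'$ has Lie algebra $\fb$, and the geometric Lie algebra of $\Pi'$ is $\fa$. The Galois images at the $s'_i$ converge to the image of $H$. Its Lie algebra is $\fh/\fb$, which contains no simple ideal of $\fa$.

\smallskip
\emph{Step 3: contradiction.}
Proposition \ref{prop:key} applies on $S'$, and gives $r(\fa,s'_i)\leq\eps h(s'_i)+O(1)$ for every $\eps>0$. Lemma \ref{lem:lower} gives $h(s'_i)=O(1+r(\fa,s'_i))$. Taking $\eps$ small, we find that $h(s'_i)$ is bounded. This contradicts Northcott's theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cond}]
(1) Write $k$ as an extension of finite degree $\delta$ of $\Q(t_1,\dots,t_n)$. Then $S$ is the generic fibre of a morphism $S_0\to\mathbb A^n_\Q$, where $S_0$ is a smooth variety over $\Q$ to which the family extends. The groups $\pi_1(S)$ and $\pi_1(S_0)$ have the same image $\Pi$. By Proposition \ref{prop:cond}, there are a constant $C_d$ and a closed subset $Z\subsetneq S_0$ such that the index is at most $C_d$ at every closed point of $S_0\smallsetminus Z$ of degree at most $d\delta$.

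Let $s\in S(K)$ lie outside $Z$, with $[K:k]\leq d$. It extends to a morphism $B\to S_0\smallsetminus Z$, where $B$ is a connected finite \'etale cover, of degree at most $d\delta$, of a dense open subset of $\mathbb A^n_\Q$. Following Serre \cite[\S10.6]{Se}, consider the cover $B'\to B$ defined by the Frattini subgroup of $\Pi_s$. By Hilbert's irreducibility theorem, $B'$ has a connected fibre over some rational point of that open subset. The point $b$ of $B$ above this rational point has degree at most $d\delta$ and satisfies $\Pi_b=\Pi_s$. So $[\Pi:\Pi_s]\leq C_d$.

(2) By noetherian induction, it suffices to prove the bounds on a dense open subset of $S$. We use the notation of \S\ref{ss:NS}. By (1), we may assume that $S$ is smooth and that all the groups $\Pi_s$ have bounded index. They then contain a fixed open normal subgroup $U\subset\Pi$. As $N_s$ is fixed pointwise by an open subgroup of $\Pi_s$, it is killed by $\fg$. Lemma \ref{lem:NS} gives $N_s=N_\eta$. So the N\'eron--Severi lattice is constant, and $T_\ell(\Br(X_{\bar s}))$ is the fixed module $T'=T/(T\cap N_\eta)$.

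If one of these fibres satisfies the $\ell$-adic Tate conjecture for divisors, then $(T'\otimes\Q_\ell/\Z_\ell)^U$ is finite \cite[Proposition 2.1.1]{CC}. The sequence \eqref{eq:kummer} then bounds $|\Br(X_{\bar s})^{G_K}[\ell^\infty]|$ for all of them.
\end{proof}

\end{document}
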